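\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=1.1in]{geometry}
\usepackage{times}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\def\Chi{\mathcal X}
\def\E{\mathcal E}
\def\T{\mathcal T}
\def\V{\mathcal V}
\def\W{\mathcal W}
\def\Z{\mathcal Z}
\def\eps{\varepsilon}
\def\RR{{\mathbb R}}
\def\EE{{\mathbb E}}
\def\Per{\operatorname{Per}}
\def\mmid{m_{\rm mid}}
\def\mins{m_{\rm in}}
\def\mout{m_{\rm out}}

\begin{document}

\title[Stability with optimal dependence on the dimension]
{Stability for Riesz potentials with optimal dependence on the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine, up to a universal factor, the best constant in the quadratic
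stability estimate for the Riesz energy of a set in $\RR^n$, for all $n\ge2$
and all orders $0<\lambda<n$. The method also bounds the squared Fraenkel
asymmetry by $Cn$ times the isoperimetric deficit, where the factor $n$ is
optimal.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

Let $A\subset\RR^n$ be a set of finite positive volume, and let $A^*$ be the
centered ball with $|A^*|=|A|$. For $0<\lambda<n$, the {\em Riesz energy}
$$
\E_\lambda(A)=\int_A\int_A|x-y|^{-(n-\lambda)}\,dxdy
$$
satisfies $\E_\lambda(A)\le\E_\lambda(A^*)$ by the Riesz--Sobolev
inequality~\cite[Theorem 3.7]{LL}. The loss in this inequality is known to
control the square of the {\em Fraenkel asymmetry}
$$
\alpha(A):=\inf_{x\in\RR^n}\frac{|A\Delta(x+A^*)|}{|A|}\,.
$$
Burchard and Chambers~\cite{BC-2020} proved such an estimate for
$1<\lambda<n$, with an unspecified constant depending on $n$ and $\lambda$.
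How large is that constant? We answer this up to a universal factor, in the
full range of parameters.

\begin{theorem}[Stability]
\label{thm:main}
There is a universal constant $c>0$ such that
$$
1-\frac{\E_\lambda(A)}{\E_\lambda(A^*)}\ \ge\
c\,\frac{\lambda(n-\lambda)}{n^2}\,\alpha^2(A)
$$
for all $n\ge2$, all $\lambda\in(0,n)$, and all $A\subset\RR^n$ of finite
positive volume. With $c=12$, the inequality fails for every $n$ and $\lambda$.
\end{theorem}

The theorem follows from an estimate for a single layer of the kernel.
Let $B=B^n$ be the unit ball and $\mu$ the Lebesgue measure normalized by
$\mu(B)=1$. For $\mu(A)=1$ and $r>0$, define the {\em deficit}
$$
\delta_r(A):=\int_B\int_B\Chi_{\{|x-y|<r\}}\,d\mu\,d\mu
-\int_A\int_A\Chi_{\{|x-y|<r\}}\,d\mu\,d\mu\ \ge0\,,
$$
and set
$$
\gamma(r):=\frac\kappa2\,r^{n+1}\Bigl(1-\frac{r^2}4\Bigr)_+^{\frac{n-1}2}\,,
\qquad \kappa:=\frac{|B^{n-1}|}{|S^{n-1}|}\,.
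$$

\begin{theorem}[Ball kernels]
\label{thm:ball}
There is a universal constant $c>0$ such that
$$
\delta_r(A)\ge c\,\gamma(r)\,\alpha^2(A)
$$
for all $n\ge2$, all $r\in(0,\sqrt2]$, and all $A$ with $\mu(A)=1$.
With $c=23$, the inequality fails for every $n$ and $r$.
\end{theorem}

Integration over $r$ gives a stability estimate for every radially
nonincreasing kernel. This estimate is optimal up to a universal factor
whenever the kernel is a convex function of $|x|^2$, see
Proposition~\ref{prop:kernels}. Besides the Riesz potentials, this class
contains the heat kernel, the logarithm, and the kernels of the fractional
perimeters
$$
\Per_\lambda(A)=\int_A\int_{\RR^n\setminus A}|x-y|^{-(n-\lambda)}\,dxdy\,,
\qquad -1<\lambda<0\,.
$$
The limit $r\to0$ yields the De Giorgi perimeter $\Per(A)$.

\begin{theorem}[Perimeters]
\label{thm:per}
There is a universal constant $c>0$ such that
$$
\frac{\Per(A)}{\Per(A^*)}-1\ge\frac cn\,\alpha^2(A)\,,\qquad
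\frac{\Per_\lambda(A)}{\Per_\lambda(A^*)}-1\ge\frac{c\,|\lambda|}n\,\alpha^2(A)
$$
for all $n\ge2$, all $\lambda\in(-1,0)$, and all $A\subset\RR^n$ of finite
positive volume. With $c=17$, both inequalities fail for every $n$
and $\lambda$.
\end{theorem}

The exponent $2$ is not new in any of these statements. For the Coulomb
energy in $\RR^3$ it goes back to~\cite{BC-2015}. The range $1<\lambda<n$ was
treated in~\cite{BC-2020} and by Fusco and Pratelli~\cite{FP}. The closest
earlier result is due to Frank and Lieb~\cite{FL,FL-note}, who built on
Christ's sharpened Riesz--Sobolev inequality~\cite{C}. They prove that
\begin{equation}
\label{eq:FL}
\delta_r(A)\ge c(n,r_0)\,\alpha^2(A)\,,\qquad 0<r_0\le r\le2-r_0\,,
\end{equation}
with $c(n,r_0)>0$, and deduce stability for all $0<\lambda<n$. In each fixed
dimension, their argument gives the correct dependence on $\lambda$, but it
does not track the dependence on $n$, and Eq.~\eqref{eq:FL} does not reach the
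limit $r\to0$. We use Eq.~\eqref{eq:FL} for finitely many dimensions.
Yan and Yao~\cite{YY} found an elementary proof that extends to bounded
densities. It produces a constant that is exponentially small in $n-\lambda$.

The quadratic isoperimetric estimate is due to Fusco, Maggi, and
Pratelli~\cite{FMP}, and its fractional version to Figalli, Fusco, Maggi,
Millot, and Morini~\cite{FFMMM}. The mass transportation proof of Figalli,
Maggi, and Pratelli~\cite{FiMP} gives a constant that is polynomial in $n$.
The power of $n$ was subsequently lowered for convex sets, see~\cite{S,H}.
These results cover anisotropic perimeters as well, for which
Harutyunyan~\cite{H} conjectures the order $n^2$; Theorem~\ref{thm:per}
concerns only the Euclidean case. We are not aware of an earlier proof of the
order $n$ for general sets. Optimal dependence on the dimension was obtained
for the Gaussian isoperimetric inequality by Barchiesi, Brancolini, and
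Julin~\cite{BBJ}, and for the Sobolev inequality by Dolbeault, Esteban,
Figalli, Frank, and Loss~\cite{DEFFL}.

Our proof borrows several ideas. The projection to the sphere and the
expansion in spherical harmonics come from Fuglede~\cite{F}, as adapted
in~\cite{C,FL-note,BC-2020}. Cutting a perturbation into ranges of different
size, to obtain a neighborhood of the optimizer that does not shrink with
$n$, follows~\cite{DEFFL}. The passage from local to global stability is a
variant of the flow argument in~\cite{C,DEFFL}. Finally,
Eq.~\eqref{eq:TZ} below is the nonlocal calibration of Cabr\'e~\cite{Cab} and
Pagliari~\cite{Pag} for the foliation by concentric spheres. Related
identities appear in the stability results of~\cite{FJ,CMR,HL}.

Two questions are left open.

\begin{question}
What is the order of the best constant for $\sqrt2<r<2$?
\end{question}
The second variation along cubic harmonics suggests $(4-r^2)\,\gamma(r)$.
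A proof would remove the convexity hypothesis from
Proposition~\ref{prop:kernels}, with a correspondingly modified constant.
Our estimates for mass far from the unit sphere do not cover this range.

\begin{question}
What is the exact value of the best constant in Theorem~\ref{thm:main}?
\end{question}
We have made no attempt to optimize $c$, and the value provided by the proof
is very small.

\section{Outline of the proof}
\label{sec:outline}

Fix $n\ge2$ and $r>0$. The letters $c,C$ denote positive constants that are
universal unless stated otherwise, and subscripts indicate further
dependence. Let $\sigma$ be the uniform probability measure on $S^{n-1}$, and
$\|\cdot\|$ the norm in $L^2(\sigma)$. The expansion of a function in
spherical harmonics is written $u=\sum_k u_k$.

We use the coordinates $x=e^{s/n}\xi$ with $\xi\in S^{n-1}$, and call $s$ the
{\em height} of $x$. Then $d\mu=e^s\,ds\,d\sigma$, and the ball $B_s$ of
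points of height less than $s$ has measure $e^s$. A second point is written
$y=e^{s'/n}\eta$. Thus $|x-y|<r$ if and only if
$$
\xi\cdot\eta>t(s,s'):=\cosh\frac{s-s'}n-\frac{r^2}2e^{-(s+s')/n}\,.
$$
Identifying sets with their characteristic functions, we put
$$
\Phi_g(x)=\int_{|x-y|<r}g(y)\,d\mu(y)\,,\qquad
\langle f,g\rangle=\int f\,\Phi_g\,d\mu\,,\qquad \E(A)=\langle A,A\rangle\,.
$$
The Riesz--Sobolev inequality says that $\E(A)\le e(\mu(A))$, where $e(V)$ is
the energy of a ball of measure $V$.

We need some standard facts about spherical harmonics, see~\cite{M}.
Averaging over the points at angle $\vartheta$ from a given point multiplies
harmonics of degree $k$ by $P^n_k(\cos\vartheta)$, where
\begin{equation}
\label{eq:Laplace}
P^n_k(t)=\EE\bigl(t+i\sqrt{1-t^2}\,Z\bigr)^k\,,
\end{equation}
and $Z$ is a coordinate of a uniform random point of $S^{n-2}$. In particular,
$\EE Z^2=\frac1{n-1}$. The integral operator with kernel
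$\Chi_{\{\xi\cdot\eta>t\}}$ on $L^2(\sigma)$ has the Funk--Hecke multipliers
\begin{equation}
\label{eq:FH}
\beta_0(t)=\sigma\{\xi_n>t\}\,,\quad
\beta_1(t)=\kappa(1-t^2)_+^{\frac{n-1}2}\,,\quad
\beta_k(t)=\beta_1(t)P^{n+2}_{k-1}(t)\quad(k\ge1)\,,
\end{equation}
as one sees by integrating the differential equation for $P^n_k$. Here
$\beta_1(t)=\int_{\{\xi_n>t\}}\xi_n\,d\sigma$, and
$\beta_0'(t)=-(n-1)\kappa(1-t^2)^{(n-3)/2}$ for $|t|<1$. We abbreviate
$$
t_0=1-\tfrac{r^2}2\,,\qquad \beta_k=\beta_k(t_0)\,,\qquad
D=D(r)=\beta_0-\beta_1\,,
$$
and note that $\gamma=\beta_1-\beta_2=\frac{r^2}2\beta_1$.

Let $\mu(A)=1$, and write $\delta=\delta_r(A)$ and $f=\Chi_A-\Chi_B$. We
expand the deficit in two ways. Let $\Phi(s)$ be the value of $\Phi_B$ at
height $s$, and $\omega(s)=|\Phi(s)-\Phi(0)|$. Since $\Phi$ is nonincreasing
and $\int f\,d\mu=0$,
\begin{equation}
\label{eq:VW}
\delta=\V-\W\,,\qquad \V=2\int|f|\,\omega\,d\mu\,,\qquad \W=\langle f,f\rangle\,.
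\end{equation}
For the second expansion, let $h(s)$ be the value of $\Phi_{B_s}$ at height
$s$. It is nondecreasing in $s$. Define the {\em tilt}
$$
\T(A)=(\mu\times\mu)\bigl\{(x,y):\ x\in A,\ y\notin A,\ |y|<|x|,\ |x-y|<r\bigr\}\,.
$$
Ordering each pair of points by height shows that
$\E(A)=2\int_Ah\,d\mu-2\T(A)$ for every set of finite measure. Hence
$e'(V)=2h(\log V)$, and the Riesz--Sobolev inequality takes the form
\begin{equation}
\label{eq:RS}
\T(A)\ge\int_Ah\,d\mu-\int_{A^*}h\,d\mu\,.
\end{equation}
For $\mu(A)=1$, we obtain
\begin{equation}
\label{eq:TZ}
\delta=2\T-2\Z\,,\qquad \Z=\int|f|\,|h-h(0)|\,d\mu\,.
\end{equation}

The distance from the ball will be measured as follows. Fix a small number
$w\le\frac1{256}$, and call $\{|s|<w\}$ the {\em shell}. Set
$$
N=\int|f|\min\{|s|,w\}\,d\mu\,,\qquad
N_0=\iint_{|s|<w}|s|\,|f|\,ds\,d\sigma\,,\qquad
m=\int_{|s|\ge w}|f|\,d\mu\,,
$$
and
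$$
u(\xi)=\int_{-w}^wf\,ds\,,\qquad U(\xi)=\int_{-w}^w|f|\,ds\,.
$$
We say that $A$ is {\em centered} if $\mu(A)=1$ and no translation of $A$
decreases $N$.

\begin{lem}[Centering]
\label{lem:center}
Every set of measure one has a centered translate. If $\mu(A)=1$ and
$N\le w^4$, then
$$
\|u\|^2\le2N_0\,,\quad \|U\|^2\le4N_0\,,\quad |N-N_0-wm|\le CwN\,,\quad
\int|f|\,d\mu\le C\sqrt N\,.
$$
If $A$ is also centered, then $\|u_0\|^2+\|u_1\|^2\le Cw^2N$.
\end{lem}

\begin{proof}
A subset of a half-line of length $l$ has first moment at least $l^2/2$.
Applying this on both sides of $s=0$ gives the first two bounds. The others
follow from $e^s=1+O(w)$ in the shell and $m\le N/w\le w\sqrt N$.

Let $\chi$ be the height, truncated at $\pm w$, so that
$N=\int f\,(\chi-w)\,d\mu$. Since $\chi-w\le0$ is Lipschitz and compactly
supported, $b\mapsto\int_{b+A}(\chi-w)\,d\mu$ is continuously differentiable
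and attains its minimum. If this occurs at $b=0$, then
$\int_{-w}^wfe^{s-s/n}ds$ is orthogonal to the linear functions. Moreover,
$\int_{-w}^wfe^sds$ has mean at most $m$ in absolute value. Both functions
differ from $u$ by at most $2wU$.
\end{proof}

\subsection*{The toy model}
Suppose that $A=\{s<u(\xi)\}$ with $u$ infinitesimal. The constraints remove
$u_0$ and $u_1$, and the two expansions become
$$
\delta\approx\sum_{k\ge2}\bigl(\beta_1-\beta_k\bigr)\|u_k\|^2
=\sum_{k\ge2}\bigl((\beta_0-\beta_k)-D\bigr)\|u_k\|^2\,,
$$
while $N\approx\frac12\|u\|^2$. This suggests that
$\delta\ge c\gamma N$. If $r$ is bounded away from zero, then $\gamma$ is
comparable to $\beta_1$, and it suffices to estimate the terms in
Eq.~\eqref{eq:VW} up to a small relative error. If $r$ is small, then $\V$
and $\W$ nearly cancel, but $\gamma$ is comparable to $D$, and we use
Eq.~\eqref{eq:TZ} instead.

\bigskip
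The difficulty is that the reduction to a thin shell in~\cite{C,BC-2020}
relies on pointwise bounds for the potential of $f$, which require the
asymmetry to be small in terms of $n$. In Section~\ref{sec:large}, which
treats large radii, we replace these bounds by concentration of measure. For
small radii, we handle the shell in Section~\ref{sec:small} by subadditivity
along great circles. The mass outside the shell is bounded in
Section~\ref{sec:tail}, in part by comparison with a smaller, translated
ball. Section~\ref{sec:reduce} removes the assumption that $N$ is small, and
the theorems are proved in Section~\ref{sec:main}.

\section{Some deformations of the ball}
\label{sec:deform}

The first two examples provide formulas for $\Phi$ and $h$. The third shows
that our constants have the right order.

\begin{example}[Translation]
Moving the ball and applying the divergence theorem, we find
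\begin{equation}
\label{eq:Phi}
\Phi'(s)=-e^{s/n}\beta_1(t(s,0))\,.
\end{equation}
\end{example}

\begin{example}[Dilation]
Differentiating $h$ with respect to the ball and the point gives
\begin{equation}
\label{eq:h}
h'(s)=e^sD(re^{-s/n})\,,\qquad
D(r)=\frac{(n-1)\kappa}2\int_0^{\min\{r,2\}}z^n
\Bigl(1-\frac{z^2}4\Bigr)^{\frac{n-3}2}dz\,.
\end{equation}
In the integral, $z=|\xi-e_n|$. For $r\le\frac14$, the density of $z$ is
nondecreasing on $[0,r]$, and so
\begin{equation}
\label{eq:D}
\tfrac16r^2\beta_0\le D\le\tfrac12r^2\beta_0\,,\qquad
\tfrac12\beta_0\le\beta_1\le\beta_0\,.
\end{equation}
Rescaling the integral in Eq.~\eqref{eq:h} shows that, for $|s|\le H$ and $r$
small in terms of $H$,
\begin{equation}
\label{eq:h-est}
h'(s)=e^sD(re^{-s/n})=D\exp\bigl(-\tfrac sn+O_H(r^2|s|)\bigr)\,,
\end{equation}
uniformly in $n$.

Next, let $-1<\lambda<n$, $\lambda\ne0$, and write
$|x|^{\lambda-n}=\int\Chi_{\{|x|<r\}}d\nu(r)$ with
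$d\nu=(n-\lambda)r^{\lambda-n-1}dr$. Let $I$ denote $|B|^{-2}\E_\lambda(B)$ or
$|B|^{-2}\Per_\lambda(B)$, according to the sign of $\lambda$. By scaling,
$V^{1+\lambda/n}I$ equals $\int e(V)\,d\nu$ in the first case and
$\int(r^nV-e(V))\,d\nu$ in the second. Since $e''(V)=2D(rV^{-1/n})\ge0$,
taking second differences in $V$ gives
$2\int D\,d\nu=|\lambda|(n+\lambda)n^{-2}I$. By Fubini's theorem,
$\int D\,d\nu$ and $\int\gamma\,d\nu$ are Beta integrals, with ratio
$\frac{n+\lambda}{n-\lambda}$. Therefore
\begin{equation}
\label{eq:Gamma}
\int_0^\infty\gamma\,d\nu=\frac{|\lambda|(n-\lambda)}{2n^2}\,I\,.
\end{equation}
\end{example}

\begin{example}[Squeeze]
\label{ex:squeeze}
Let $Y(\xi)=\xi_1\xi_2$, so that $\|Y\|_{L^1}=\frac2{\pi n}$ and
$\|Y\|^2=\frac1{n(n+2)}$. The set $A_\eps=\{e^s<1+\eps Y(\xi)\}$ has measure
one. Since $A_\eps=-A_\eps$, we have for every $x$
$$
\mu(B\Delta(x+B))\le\mu((-x+B)\Delta(x+B))\le2\mu(A_\eps\Delta(x+B))\,.
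$$
Hence $\alpha(A_\eps)\ge\frac13\mu(A_\eps\Delta B)\ge\frac2{3\pi}\eps\|Y\|$.
As $\eps\to0$, dominated convergence yields
$$
\frac\T{\eps^2}\to\frac12\iint_{|\xi-\eta|<r}(Y(\xi)-Y(\eta))_+^2\,d\sigma d\sigma
=\frac{\beta_0-\beta_2}2\|Y\|^2\,,\qquad
\frac\Z{\eps^2}\to\frac D2\|Y\|^2\,.
$$
Thus $\eps^{-2}\delta_r\to\gamma(r)\|Y\|^2$. Moreover,
$0\le\delta_r\le2\T\le C_n\eps^2r^{n+1}$, and $\delta_r=0$ for $r\ge3$.
Consequently, for every locally finite measure $\nu$ on $(0,\infty)$ with
$\int\gamma\,d\nu<\infty$,
\begin{equation}
\label{eq:upper}
\limsup_{\eps\to0}\frac{\int\delta_r(A_\eps)\,d\nu}{\alpha^2(A_\eps)}
\le\frac{9\pi^2}4\int\gamma\,d\nu\,.
\end{equation}
Similarly, expanding the area of a radial graph gives
$\Per(A_\eps)/\Per(B)-1\sim\frac{n+1}{2n^2}\eps^2\|Y\|^2$.
\end{example}

\section{Large radii}
\label{sec:large}

This section compares the first and second variations in Eq.~\eqref{eq:VW}.

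\begin{prop}[Local stability for large radii]
\label{prop:large}
Let $r_0\in(0,1)$. There are positive constants $w,N_*,n_1,c$, depending only
on $r_0$, such that $\delta\ge c\beta_1N$ whenever $n\ge n_1$,
$r_0\le r\le\sqrt2$, and $A$ is centered with $N\le N_*$.
\end{prop}

Throughout the section, constants may depend on $r_0$, and $n$ is large. The
symbol $o(1)$ refers to $N\to0$ with $w$ fixed, uniformly in $n$, $r$, and $A$.
We have $0\le t_0\le1-r_0^2/2$. Put $a=t_0/(1+t_0)$, and fix
$a_0<a_1<\frac12$, depending only on $r_0$, with $a+\frac1n\le a_0$. Set
$$
\ell(s)=\max\{1,e^{-a_0s}\}\,,\qquad S=\min\{1/t_0,\sqrt n\}\ge1\,.
$$

\begin{lem}[Bounds on the kernel]
\label{lem:kernel}
With $t=t(s,s')$, we have
\begin{gather}
\label{eq:k1}
\beta_1(t)+\kappa(1-t^2)_+^{\frac{n-2}2}+|\partial_s\beta_0(t)|
+|\partial_{s'}\beta_0(t)|\le C\beta_1\ell(s)\ell(s')\,,\\
\label{eq:k2}
|\beta_0(t)-\beta_0|\le C\beta_1(|s|+|s'|)\,\ell(s)\ell(s')\,.
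\end{gather}
Furthermore, $\omega(s)=(1+O(|s|))\beta_1|s|$ for $|s|\le1$, and
\begin{equation}
\label{eq:k3}
\omega(s)\ge c\beta_1\min\{|s|,S\}\quad(s\in\RR)\,,\qquad \beta_0\le CS\beta_1\,.
\end{equation}
\end{lem}

\begin{proof}
Let $z=(s+s')/n$ and $\tilde t=(1-\frac{r^2}2e^{-z})_+$. Then
$(1-t^2)_+\le1-\tilde t^2$. The derivative of $\log(1-\tilde t^2)$ in $z$
equals $-2\tilde t/(1+\tilde t)$, which is nonincreasing. By concavity,
$$
(1-t^2)_+\le(1-t_0^2)e^{-2az}\,.
$$
Where $t<1$, we also have
$n|\partial_st|\le\sinh\frac{|s-s'|}n+\frac{r^2}2e^{-z}\le1+2e^{-z}$, and
likewise for $s'$. Since $1-t_0^2\ge c$, these bounds imply
Eq.~\eqref{eq:k1}. Integration along the segment from $(0,0)$ to $(s,s')$
gives Eq.~\eqref{eq:k2}.

For $|s|\le S$, we have $|t(s,0)-t_0|\le C|s|/n$, and hence
$$
\log\frac{\beta_1(t(s,0))}{\beta_1}=O\Bigl(t_0|s|+\frac{s^2}n\Bigr)\,.
$$
The claims about $\omega$ follow from Eq.~\eqref{eq:Phi} and monotonicity.
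Finally, $\beta_1/\beta_0$ is the mean of $\xi_n$ on $\{\xi_n>t_0\}$, which is
at least $\max\{t_0,2\kappa\}\ge c/S$.
\end{proof}

\begin{lem}[Concentration]
\label{lem:conc}
Fix $L,\Lambda,\tau_0>0$. If $N$ is sufficiently small, then for every $n\ge3$
and every $L\sqrt n$-Lipschitz function $\psi$ on $S^{n-1}$ with
$\|\psi\|^2\le LN$,
$$
\int(|\psi|-\tau)_+\,d\sigma\le Ne^{-\Lambda\tau}\,,\qquad\tau\ge\tau_0\,.
$$
\end{lem}

\begin{proof}
Let $Q$ be the tail function of the standard Gaussian. By the Gaussian form of
the isoperimetric inequality on the sphere~\cite{BL}, the geodesic
$z$-neighborhood of a set of measure $Q(b)$ has measure at least
$Q(b-z\sqrt{n-2})$. Define $b$ by $Q(b)=4LN/\tau_0^2$, so that $b\to\infty$ as
$N\to0$. The set $\{|\psi|>\tau_0/2\}$ has measure at most $Q(b)$, and it
contains the $\frac\tau{2L\sqrt n}$-neighborhood of $\{|\psi|>\tau\}$.
Therefore
$$
\sigma\{|\psi|>\tau\}\le Q\bigl(b+\tfrac\tau{4L}\bigr)\le Q(b)e^{-b\tau/(4L)}\,,
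\qquad\tau\ge\tau_0\,.
$$
Integrate in $\tau$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
By Lemma~\ref{lem:kernel},
\begin{equation}
\label{eq:V}
\V\ge2(1-Cw)\beta_1N_0\,,\qquad \V\ge c\beta_1N\,.
\end{equation}
Let $f_0$ be the restriction of $f$ to the shell, and put
$$
F=A\setminus B_w\,,\quad F_1=F\cap B_S\,,\quad F_2=F\setminus B_S\,,\quad
G=B_{-w}\setminus A\,,\quad g=f_0-\Chi_G\,.
$$
Write $[p,q]=\langle p,q\rangle-\beta_0\int p\,d\mu\int q\,d\mu$. Since $f$ has
mean zero,
$$
\W=[f_0,f_0]+[F,F]+2[F_2,g]+2[F_1,g]-[G,g]-[G,f_0]\,.
$$

{\em Step 1.}\ For $x,y$ in the shell, $\Chi_{\{|x-y|<r\}}$ agrees with
$\Chi_{\{\xi\cdot\eta>t_0\}}$ unless $\xi\cdot\eta$ lies in the interval
$t([-w,w]^2)$. By Eq.~\eqref{eq:k1}, the exceptional $\eta$ have measure at
most $Cw\beta_1$ for each $\xi$. Let $M=\int_{-w}^wfe^sds$. Schur's test gives
$$
[f_0,f_0]\le\sum_{k\ge1}\beta_k\|M_k\|^2+Cw\beta_1\|U\|^2\,.
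$$
By Eqs.~\eqref{eq:Laplace} and~\eqref{eq:FH}, for $k\ge2$,
$$
|\beta_k|\le\beta_1\Bigl(t_0^2+\frac{1-t_0^2}{n+1}\Bigr)^{1/2}\le(1-c_1)\beta_1
$$
with $c_1=c_1(r_0)>0$. Since $|M-u|\le2wU$, Lemma~\ref{lem:center} and
Eq.~\eqref{eq:V} imply that $[f_0,f_0]\le(1-c_1+Cw)\V$.

{\em Step 2.}\ By the bathtub principle, every $X\subset B$ with $\mu(X)\le m$
satisfies
\begin{equation}
\label{eq:bath}
\int_X(1+|s|)\ell(s)\,d\mu\le C\int_Xe^{-a_1s}d\mu\le Cm^{1-a_1}=o(1)\sqrt N\,.
\end{equation}
The Riesz--Sobolev inequality and Eq.~\eqref{eq:k2} therefore give
$[F,F]\le[F^*,F^*]=o(1)\V$.

If $x,y\notin B$, then $|x-y|\ge|\xi-\eta|$. Since the positive part of $g$ is
supported in $B_w\setminus B$, we have $\Phi_g\le2w\beta_0$ outside $B$. Also,
$|\int g\,d\mu|\le m\le w$. By Eq.~\eqref{eq:k3},
$$
[F_2,g]\le3w\beta_0\,\mu(F_2)\le Cw\V\,.
$$

{\em Step 3.}\ The remaining terms have the form $[X,q]$, with $X\in\{F_1,G\}$
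and $q\in\{g,f_0\}$. Write $\Phi_q=\bar\Phi_q+\Psi$, where
$\bar\Phi_q(s)=\int\beta_0(t(s,s'))\,q(y)\,d\mu(y)$ is the spherical mean. By
Eq.~\eqref{eq:k2},
$$
\int_X\Bigl|\bar\Phi_q-\beta_0\int q\,d\mu\Bigr|\,d\mu
\le C\beta_1\int_X(1+|s|)\ell\,d\mu\int|q|(1+|s|)\ell\,d\mu\,.
$$
By Eqs.~\eqref{eq:k3} and~\eqref{eq:bath}, the first integral on the right is
at most $o(1)\sqrt N+C\V/\beta_1$, and the second is at most $C\sqrt N$. The
radial part thus contributes $o(1)\V$.

{\em Step 4.}\ It remains to bound $\int_X|\Psi|\,d\mu$. Define
$\psi_s(\xi)=\Psi(e^{s/n}\xi)/(\beta_1\ell(s))$. We claim that
\begin{equation}
\label{eq:psi}
\|\psi_s\|^2\le C_wN\,,\qquad {\rm Lip}(\psi_s)\le C\sqrt n\,.
\end{equation}
Recall that $|\beta_k(t)|\le\beta_1(t)$ for $k\ge1$. As in Step 1, we replace
$t(s,s')$ by $t(s,0)$ for $y$ in the shell. The contribution of $f_0$ to
$\|\Psi(e^{s/n}\,\cdot)\|$ is then at most
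$$
\beta_1(t(s,0))\|M\|+Cw\beta_1\ell(s)\|U\|\le C\beta_1\ell(s)\sqrt N\,.
$$
By Schwarz' inequality and $2a_0<1$, the contribution of $G$ is at most
$$
\int_{-\infty}^0\beta_1(t(s,s'))\,\|\Chi_G(e^{s'/n}\,\cdot)\|\,e^{s'}ds'
\le C\beta_1\ell(s)\sqrt m\,.
$$
This proves the first bound. For the second, move the center of the cap
$\{\xi\cdot\eta>t\}$ at unit speed. The rim of the cap has normalized area
$(n-1)\kappa(1-t^2)_+^{(n-2)/2}$, and its mean absolute normal velocity is at
most $(n-1)^{-1/2}$. Since $|q|\le\Chi_{B_w}$, Eq.~\eqref{eq:k1} and
integration in $s'$ give the claim.

On $F_1$ we have $\ell=1$. By Lemma~\ref{lem:conc}, with $\tau_0=w^2$ and
$\Lambda$ arbitrarily large,
$$
\int_{F_1}|\Psi|\,d\mu\le w\beta_1\int_{F_1}s\,d\mu
+\beta_1\int_w^\infty\!\!\int(|\psi_s|-ws)_+\,d\sigma\,e^sds\le(Cw+o(1))\V\,.
$$
Similarly,
$$
\int_G|\Psi|\,d\mu\le w^2\beta_1m
+\beta_1\int_{-\infty}^0\int\bigl(\ell(s)|\psi_s|-w^2\bigr)_+\,d\sigma\,e^sds\,.
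$$
The inner integral is at most $C_w\ell^2(s)N$ by Eq.~\eqref{eq:psi}, and
$\ell^2(s)e^s$ is integrable on $(-\infty,0)$. On bounded intervals of $s$, the
inner integral is $o(1)N$ by Lemma~\ref{lem:conc}. So this term is also at most
$(Cw+o(1))\V$.

Altogether, $\W\le(1-c_1+Cw+o(1))\V$. We choose first $w$ and then $N_*$ so
that $\delta\ge\frac12c_1\V$, and apply Eq.~\eqref{eq:V}.
\end{proof}

\section{Small radii}
\label{sec:small}

We turn to the expansion in Eq.~\eqref{eq:TZ}.

\begin{prop}[Local stability for small radii]
\label{prop:small}
There are universal positive constants $w,N_*,r_0,c$ such that $\delta\ge cDN$
whenever $n\ge2$, $r\le r_0$, and $A$ is centered with $N\le N_*$.
\end{prop}

For an interval $I$, let $\T(I)$ be the part of $\T(A)$ that comes from pairs
with $s,s'\in I$. Let $\T_H$ be the part that comes from pairs with $s>-H$ and
$s'<H$. Clearly, $\T([-H,H])\le\T_H$.

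\begin{lem}[Upper bound on the tilt]
\label{lem:upper}
Let $H\ge w$ and $\mu(A)=1$. If $r$ and $N$ are small in terms of $w$ and $H$,
then
\begin{equation}
\label{eq:TH}
\T_w\le\tfrac12\delta+(1+Cw)DN\,,\qquad \T_H\le\tfrac12\delta+C_HD(N+m)\,.
\end{equation}
\end{lem}

\begin{proof}
We have $\T(A)=\T_H+\T(A\cup B_H)+\T(A\cap B_{-H})$. By Eqs.~\eqref{eq:RS}
and~\eqref{eq:h-est},
\begin{align*}
\T(A\cup B_H)&\ge\int_{A\setminus B_H}(h-h(H))\,d\mu-C_HDm^2\,,\\
\T(A\cap B_{-H})&\ge\int_{B_{-H}\setminus A}(h(-H)-h)\,d\mu-C_HDm^2\,,
\end{align*}
where $C_H$ is bounded for $H\le1$. Let $s_H$ be the height truncated at
$\pm H$. Subtracting these bounds from Eq.~\eqref{eq:TZ} yields
$$
\T_H\le\tfrac12\delta+\int|f|\,|h(s_H)-h(0)|\,d\mu+C_HDm^2\,.
$$
Now use Eq.~\eqref{eq:h-est} and $m^2\le N^2/w^2\le wN$.
\end{proof}

The lower bound is a Poincar\'e inequality that holds for arbitrary sets,
however small $r$ is compared with the thickness of the layer.

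\begin{lem}[Thin layers]
\label{lem:layer}
Let $0<\eps\le\frac14$ and $r\le\varphi\le\frac14$. Let $I\subset[-\eps,\eps]$
be a closed interval that contains $0$ and has length at most
$\frac12\varphi\sqrt\eps$. For a set $A$ of any finite measure, put
$v=\int_If\,ds$ and $N_I=\int\!\int_I|s|\,|f|\,ds\,d\sigma$. Then
\begin{align}
\label{eq:Poincare}
\T(I)&\ge\bigl(\tfrac43-C\eps\bigr)D
\bigl(N_I-\tfrac12\|v_0\|^2-\tfrac12\|v_1\|^2\bigr)\,,\\
\label{eq:Nash}
\T(I)&\ge c\,\varphi^{-2}D\bigl(N_I-C_\varphi\|v\|_{L^1}^2\bigr)\,.
\end{align}
\end{lem}

\begin{proof}
Let $r'=re^{-2\eps/n}$ and $\tau=r\sqrt\eps$. If $s,s'\in I$, $|s-s'|<\tau$,
and $|\xi-\eta|<r'$, then
$$
|x-y|^2=e^{\frac{s+s'}n}\Bigl(4\sinh^2\frac{s-s'}{2n}+|\xi-\eta|^2\Bigr)
<r^2e^{2\eps/n}\Bigl(\frac\eps n+e^{-4\eps/n}\Bigr)\le r^2\,.
$$
Let $\chi_\xi(s)$ equal $\Chi_A(e^{s/n}\xi)$ for $s\in I$, one below $I$, and
zero above $I$. For a uniform random pair $(\xi,\eta)$ at angle $\vartheta$,
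define
$$
\Omega(z,\vartheta)=\EE\int_\RR\bigl(\chi_\xi(s+z)-\chi_\eta(s)\bigr)_+\,ds\,,
\qquad z>0\,.
$$
The integrand vanishes unless $s,s+z\in I$. From now on, let $\vartheta$ be the
angle of a uniform random pair conditioned on $|\xi-\eta|<r'$, an event of
probability $\beta_0'$, say. Then
$$
\T(I)\ge e^{-2\eps}\beta_0'\;\EE\int_0^\tau\Omega(z,\vartheta)\,dz\,.
$$

Set $J=\lfloor\varphi/r\rfloor$. Taking $J$ equal steps along a random great
circle, and $J$ equal steps in height, shows that
$\Omega(Jz,J\vartheta)\le J\,\Omega(z,\vartheta)$. Since $J\tau$ is at least
the length of $I$,
$$
\int_0^\tau\Omega(z,\vartheta)\,dz\ge J^{-2}\int_0^\infty\Omega(z,J\vartheta)\,dz\,.
$$
The last integral is the expectation of
$\iint_{s>s'}\chi_\xi(s)(1-\chi_\eta(s'))\,ds\,ds'$ over pairs at angle
$J\vartheta$. We substitute $\chi=\Chi_{\{s<0\}}+f\Chi_I$ and use the symmetry
between $\xi$ and $\eta$ to evaluate it as $N_I-\frac12\EE\,v(\xi)v(\eta)$.
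Therefore
\begin{equation}
\label{eq:layer}
\T(I)\ge e^{-2\eps}\beta_0'J^{-2}
\Bigl(N_I-\frac12\sum_{k\ge0}\lambda_k\|v_k\|^2\Bigr)\,,\qquad
\lambda_k=\EE P^n_k(\cos J\vartheta)\,.
\end{equation}
As in Lemma~\ref{lem:center}, $N_I\ge\frac12\|v\|^2$. By Eq.~\eqref{eq:h},
$$
\beta_0'\,\EE(1-\cos\vartheta)=D(r')=e^{O(\eps)}D\,.
$$

Note that $J\vartheta\le0.3$. For $n\ge3$ and $0\le\theta\le0.3$, we have
$1-P^n_2(\cos\theta)=\frac n{n-1}\sin^2\theta$. For $k\ge3$,
Eq.~\eqref{eq:Laplace} gives
$$
P^n_k(\cos\theta)\le\EE\bigl(1-(1-Z^2)\sin^2\theta\bigr)^{3/2}
\le1-\tfrac34\sin^2\theta+\tfrac12\sin^4\theta\,.
$$
So $1-P^n_k(\cos\theta)\ge\frac23\theta^2$ for all $k\ge2$. For $n=2$, the
angle $J\vartheta$ is uniform on an interval $[0,\theta]$, and
$1-\lambda_k=1-\frac{\sin k\theta}{k\theta}\ge\frac12\theta^2$ for $k\ge2$. In
either case,
$$
1-\lambda_k\ge\zeta:=\tfrac43J^2\,\EE(1-\cos\vartheta)\,,\qquad k\ge2\,,
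$$
where $\zeta<1$. The bracket in Eq.~\eqref{eq:layer} is thus at least
$\zeta(N_I-\frac12\|v_0\|^2-\frac12\|v_1\|^2)$. This proves
Eq.~\eqref{eq:Poincare}.

The density of $\vartheta$ is nondecreasing on its support, so
$J\vartheta\ge\varphi/12$ with probability at least $\frac34$. For $n\ge3$,
Markov's inequality gives $Z^2\le\frac34$ with probability at least $\frac13$.
By Eq.~\eqref{eq:Laplace}, there is a $k_0$ depending only on $\varphi$ such
that $\lambda_k\le\frac78$ for $k>k_0$. For $n=2$, this follows from the
explicit formula. Beckner's hypercontractive inequality~\cite{Be} states that
$\|Y\|_{L^4}\le3^{k/2}\|Y\|$ for harmonics of degree $k$, in every dimension.
By duality and H\"older's inequality,
$$
\sum_{k\le k_0}\|v_k\|^2\le C_\varphi\|v\|_{L^{4/3}}^2
\le C_\varphi\|v\|_{L^1}\|v\|\le\tfrac1{16}\|v\|^2+C_\varphi\|v\|_{L^1}^2\,.
$$
Hence the bracket in Eq.~\eqref{eq:layer} is at least
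$\frac1{16}N_I-C_\varphi\|v\|^2_{L^1}$. Since
$\beta_0'J^{-2}\ge\varphi^{-2}D(r')$, we obtain Eq.~\eqref{eq:Nash}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Apply Eq.~\eqref{eq:Poincare} with $I=[-w,w]$, $\eps=w$, and
$\varphi=\frac14$. By Lemmas~\ref{lem:center} and~\ref{lem:upper},
$$
\tfrac43D\,(N-wm)-CwDN\le\T(I)\le\tfrac12\delta+(1+Cw)DN\,.
$$
Proposition~\ref{prop:tail} below says that $m\le N+C\delta/D$. It follows
that $(\frac13-Cw)DN\le C\delta$, and we fix $w$ small.
\end{proof}

\section{Mass far from the sphere}
\label{sec:tail}

The trivial bound on the mass outside the shell is $m\le N/w$. Here we remove
the factor $1/w$. Centering plays no role in this section.

\begin{prop}[Tail estimate]
\label{prop:tail}
There is a universal constant $C$ with the following property. For each
sufficiently small $w$, there are $r_0,N_*>0$, depending only on $w$, such that
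$$
m\le N+C\delta/D
$$
whenever $n\ge2$, $r\le r_0$, $\mu(A)=1$, and $N\le N_*$.
\end{prop}

Given $H\ge161$, we split $m$ into
$$
\mins=\mu(B_{-H}\setminus A)\,,\qquad
\mmid=\int_{w\le|s|\le H}|f|\,d\mu\,,\qquad
\mout=\mu(A\setminus B_H)\,.
$$
In the three lemmas below, $r$ and $N$ are assumed to be small in terms of the
parameters $w,H,\eps,L$, but not in terms of $n$.

\begin{lem}[Intermediate heights]
\label{lem:mid}
For each $\eps>0$, we have $\mmid\le\eps\,(N+m+\delta/D)$.
\end{lem}

\begin{proof}
Let $\varphi\le w$. Cover $\{w\le|s|\le H\}$ by the outer halves (those farther
from $0$) of intervals $I$ of length $\varphi/4$. We arrange that these
intervals lie in $\{w/2\le|s|\le H+1\}$ and overlap at most twice. For each
$I$, dilate space so that its inner endpoint moves to height zero. By
Eq.~\eqref{eq:h-est}, this changes $\mu$, $\T$, and $D$ by factors bounded in
terms of $H$. Now apply Eq.~\eqref{eq:Nash}, with $\frac14$ in the role of
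$\eps$. The mass of $|f|$ in the outer half of $I$ is at most
$C_HN_I/\varphi$, and $\sum_I\|v\|_{L^1}\le C_HN/w$. Summation gives
$$
\mmid\le C_H\,\varphi\,\T_{H+1}/D+C_{H,\varphi,w}N^2\,.
$$
We insert Eq.~\eqref{eq:TH}, and choose first $\varphi$ and then $r$ and $N$
small.
\end{proof}

\begin{lem}[Deep holes]
\label{lem:in}
If $w$ is below a universal constant, then $\mins\le40\,\mmid+C\delta/D$.
\end{lem}

\begin{proof}
Let $\rho=e^{-w/n}$ and $\tilde r=r/\rho\le\frac1{10}$. By Eq.~\eqref{eq:Phi}
and scaling, the potential of $\rho B$ at $|x|=\rho(1+\tau)$ equals
$\int_\tau^\infty p$, where
$$
p(\tau)=\rho^nn\kappa\bigl((\tilde r^2-\tau^2)_+\,q(\tau)\bigr)^{\frac{n-1}2}\,,
\qquad q(\tau)=\frac{(2+\tau)^2-\tilde r^2}{4(1+\tau)^2}\,.
$$
For $|\tau|\le\tilde r$, we have $-2\le(\log q)'\le-\frac12$. Hence, for
$\tau\ge0$, the function $e^{n\tau/8}p(\tau)$ is nonincreasing, and
$p(-\tau)\ge(1+\frac{n\tau}4)p(\tau)$. Set
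$$
\Lambda=\int_0^\infty n\tau\,p(\tau)\,d\tau\,,\qquad
d=\min\Bigl\{\frac{40}n,\frac14\Bigr\}\,.
$$
Since $p\ge cn\beta_1$ on $[0,r/n]$, Eq.~\eqref{eq:D} gives $\Lambda\ge cD$.
Comparison with $e^{-n\tau/8}$ shows that
$\int_{40/n}^\infty n\tau p\le6e^{-5}\Lambda<\Lambda/20$, and $p$ vanishes
beyond $\frac14$. Since $h(-w)=\int_0^\infty p$, we obtain
\begin{equation}
\label{eq:deep}
\Phi_{\rho B}(x)-2h(-w)\ge\frac14\int_0^dn\tau p\,d\tau-\int_d^\infty p\,d\tau
\ge\frac\Lambda5\,,\qquad|x|\le\rho(1-d)\,.
\end{equation}

Let $G=\rho B\setminus A$. For $R\in[1-2d,1-d]$, put $G_R=G\cap R\rho B$ and
$m_R=\mu(G_R)\le m$. Since $B_{-H}\subset R\rho B$, we have $\mins\le m_R$ and
$\mu(G\setminus G_R)\le\mmid$. Filling the holes $G_R$ changes the energy by
$$
\E(A\cup G_R)-\E(A)=2\langle G_R,A\rangle+\langle G_R,G_R\rangle
\ge\langle G_R,\rho B\rangle-2\langle R\rho B,G\setminus G_R\rangle\,.
$$
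Here we have used $\Chi_A\ge\Chi_{\rho B}-\Chi_G$ and
$\langle G_R,G_R\rangle\le\langle G_R,\rho B\rangle$. By the Riesz--Sobolev
inequality and Eq.~\eqref{eq:h-est}, the left hand side is at most
$$
\delta+e(1+m_R)-e(1)\le\delta+2m_Rh(-w)+CD(w+m)m_R\,.
$$
For $w$ and $m$ small, Eq.~\eqref{eq:deep} implies that
$$
\tfrac1{10}\Lambda\,\mins\le\delta+2\langle R\rho B,G\setminus G_R\rangle\,.
$$
At a point with $|y|=R'\rho\ge R\rho$, the potential of $R\rho B$ is at most
$\int_{R'-R}^\infty p$, because $R\rho B$ lies in an internally tangent ball of
radius $\rho$. The average of $\langle R\rho B,G\setminus G_R\rangle$ over $R$
is therefore at most $\frac\Lambda{nd}\mmid\le2\Lambda\,\mmid$.
\end{proof}

\begin{lem}[Distant mass]
\label{lem:out}
If $L\ge4$ and $H\ge16L+2$, then
$$
\mout\le C_L\mmid+\frac CL(N+m)+C\delta/D\,.
$$
\end{lem}

\begin{proof}
We may assume that $N>0$. Let $R\in[e^{1/n},e^{2/n}]$, and let $B'$ be a ball
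with $\mu(B')\le e^{-L}$, possibly empty. Put $F=A\setminus(RB\cup B')$ and
$m'=\mu(F)\le m\le e^{-L}$. Since $A\setminus F\subset RB\cup B'$,
$$
\E(A)-\E(A\setminus F)\le\E(B'\cup F)-\E(B')+2\langle F,RB\setminus B'\rangle\,.
$$
We apply the Riesz--Sobolev inequality to both $A\setminus F$ and $B'\cup F$.
The left hand side is at least $2m'h(-1)-\delta$, while
$\E(B'\cup F)-\E(B')\le2m'h(1-L)$. By Eq.~\eqref{eq:h-est}, $h'\ge D/2$ on
$[-L,0]$. Hence
\begin{equation}
\label{eq:barrier}
\tfrac12LD\,m'\le\delta+2\langle F,RB\setminus B'\rangle\,.
\end{equation}

Since $\sqrt n\,\xi_n$ converges in law to a Gaussian, there are $n_0\ge14$ and
$\theta_*<\frac12$, depending only on $L$, such that $(n-3)b^2\ge32L$ whenever
$n\ge n_0$ and $\sigma\{\xi_n>b\}\le\theta_*$.

Suppose first that $n<n_0$, and take $B'=\emptyset$. Then $\mout\le m'$, and
$\Phi_{RB}\le r^n\Chi_{(R+r)B}$. For $r\le1/n_0$, the average of
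$\langle F,RB\rangle$ over $R$ is at most $nr^{n+1}\mmid\le C_LD\,\mmid$. The
claim follows from Eq.~\eqref{eq:barrier}.

Now let $n\ge n_0$. On each sphere about the origin, replace $A$ by the cap of
the same measure centered in the direction $e_n$. By the Baernstein--Taylor
inequality~\cite{BT}, applied to each pair of spheres, this does not decrease
$\E$. It preserves $N$, $m$, $\mmid$, and $\mout$. We may thus assume that the
slice of $A$ at height $s$ is such a cap, of measure $\theta(s)$. Define
$\theta_0\le\theta_*$ and $b>0$ by
$$
\theta_0=8\mmid+N/L=\sigma\{\xi_n>b\}\,.
$$

{\em Step 1: Choice of $R$.}\ Call a height $s\in[\frac12,2]$ {\em bad} if
$\theta(s)>\theta_0$. The bad heights have measure at most $\frac18$. Let $s_0$
minimize $\int_{1/2}^s(\Chi_{\rm bad}-\frac12)$ over $[\frac12,2]$. Then
$s_0\ge\frac74$, and for each $z\le1$, at most half of $[s_0-z,s_0]$ is bad.
Set $R=e^{s_0/n}$.

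Let $x=e^{s/n}\xi$ with $s\ge s_0$. We claim that $k(s')=\beta_0(t(s,s'))$ has
the property that
\begin{equation}
\label{eq:mono}
e^{s'/2}k(s')\ \text{is nondecreasing for}\ s'\le s\,.
\end{equation}
Indeed, $k(s')$ is the measure of a cap with chordal radius $z$, where
$|y|z^2=(r^2-(|x|-|y|)^2)_+/|x|$ is nondecreasing in $|y|\le|x|$. For $n\ge3$,
multiplying the chordal radius of a cap by $j\ge1$ multiplies its measure by at
most $j^{n-1}$. This proves the claim. The same argument at $s=0$ gives
$h(0)\le2\beta_0$, so that
\begin{equation}
\label{eq:PhiR}
\Phi_{RB}(x)\le h(2)\le C\beta_0\,.
\end{equation}

Suppose that $\xi_n\le b$. The cap $\{\eta_n>b\}$ lies in an open hemisphere
that does not contain $\xi$. By reflection, it covers at most half of any cap
centered at $\xi$. Thus, at each height that is not bad, at most half of the
points within distance $r$ of $x$ belong to $A$. By Eq.~\eqref{eq:mono}, the
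interval $[s_0-1,s_0]$ carries at least the fraction $1-e^{-1/2}$ of
$\Phi_{RB}(x)=\int_{-\infty}^{s_0}k(s')e^{s'}ds'$. As the integrand is
nondecreasing, at most half of this portion comes from bad heights. Therefore
\begin{equation}
\label{eq:low}
\Phi_{RB}(x)\le11\,\Phi_{RB\setminus A}(x)\,,\qquad |x|\ge R\,,\ \xi_n\le b\,.
\end{equation}

{\em Step 2: Choice of $B'$.}\ Let $z_0=Rb/2$ and $\tau=4L/(nz_0)\le z_0$, and
take
$$
B'=\bigl\{y:\ |y|^2<R^2+2\tau(y_n-z_0)\bigr\}\,.
$$
This is a ball of squared radius $R^2-2\tau z_0+\tau^2\le R^2-4L/n$. Since
$R^2\le\frac43$, we have $\mu(B')\le e^{2-3L/2}\le e^{-L}$.

If $y\in B'$ has height $s'>s_0$, then
$$
\eta_n>\frac R\tau\sinh\frac{s'-s_0}n\ge\frac{b\,(s'-s_0)}{8L}\,.
$$
For $s'-s_0\ge16L$, this exceeds $b$ by at least $b(s'-s_0)/(16L)$. The
logarithmic derivative of the density of $\eta_n$ is at most $-(n-3)b$ beyond
$b$. So the slice of $B'$ at such a height has measure at most
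$\theta_0e^{-2(s'-s_0)}$. Integration gives $\mu(B'\setminus B_H)\le\theta_0$,
and hence
\begin{equation}
\label{eq:mout}
\mout\le m'+\theta_0\,.
\end{equation}

{\em Step 3: The interaction.}\ Let $|x|\ge R$ and $\xi_n>b$. The lens
$RB\cap(x+rB)$ is symmetric under rotations about $\xi$. Each of its points has
the form $y=y_\parallel\xi+y_\perp$, with $y_\parallel\ge\frac34R$ and
$|y_\perp|\le r$. If $y\notin B'$, then $y_n<z_0$, which forces
$|y_\perp\cdot e_n|\ge b/4$. By Chebyshev's inequality and
Eqs.~\eqref{eq:PhiR} and~\eqref{eq:D},
$$
\Phi_{RB\setminus B'}(x)\le\frac{16r^2}{(n-1)b^2}\,\Phi_{RB}(x)\le CD\,.
$$
Combining this with Eq.~\eqref{eq:low}, and using Eq.~\eqref{eq:TH} at
height $2$, we obtain
$$
\langle F,RB\setminus B'\rangle\le CDm+11\,\langle F,RB\setminus A\rangle
\le CDm+11\,\T_2\le C\delta+CD(N+m)\,.
$$
The constants here are universal. The lemma now follows from
Eqs.~\eqref{eq:barrier} and~\eqref{eq:mout}.
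\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tail}]
By Lemmas~\ref{lem:in} and~\ref{lem:out},
$$
m\le C_L\mmid+\frac CL(N+m)+C\delta/D\,.
$$
Fix $L$ so that $C/L\le\frac14$, and set $H=\max\{161,16L+2\}$. With
$\eps=1/(4C_L)$, Lemma~\ref{lem:mid} gives $m\le\frac12(N+m)+C\delta/D$.
\end{proof}

\section{Geometric reduction}
\label{sec:reduce}

It remains to pass from small values of $N$ to arbitrary sets.

\begin{prop}[From local to global]
\label{prop:reduce}
Fix $n$, $r$, $w$, and $N_*\in(0,w^4]$. If $\delta\ge c_0N$ for all centered
sets with $N\le N_*$, then $\delta\ge c\,c_0N_*\,\alpha^2$ for all sets of
measure one.
\end{prop}

\begin{proof}
Let $\hat N(A)$ be the value of $N$ for a centered translate of $A$. This
functional is continuous with respect to symmetric difference, and it vanishes
on balls. If $\hat N(A)\le N_*$, then $\alpha^2\le C\hat N(A)$ by
Lemma~\ref{lem:center}, and we are done.

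Otherwise, we use polarization. Given a half-space, this operation reflects
into it those points of $A$ outside it whose mirror images are not in $A$.
Polarization preserves measure and does not decrease $\E$. Moreover, a suitable
sequence of iterated polarizations $A_j$ of $A_0=A$ converges in measure to
$B$, see~\cite{BS,VS}. Choose $j$ with $\hat N(A_j)>N_*\ge\hat N(A_{j+1})$, and
let $\{x\cdot\xi<b_0\}$ be the half-space used in this step. The polarization
of $A_j$ with respect to $\{x\cdot\xi<b\}$ depends continuously on $b$, and it
converges to $A_j$ as $b\to\infty$. For some $b\ge b_0$, we therefore obtain a
set $\tilde A$ with $\hat N(\tilde A)=N_*$. It follows that
$\delta_r(A)\ge\delta_r(\tilde A)\ge c_0N_*$. Since $\alpha\le2$, this proves
the claim.
\end{proof}

\section{Proof of Theorems~\ref{thm:main}--\ref{thm:per}}
\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:ball}]
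Let $r_0\le\frac14$ be as in Proposition~\ref{prop:small}, and let $n_1$ be the
corresponding dimension in Proposition~\ref{prop:large}. Both are universal.
For $r\le r_0$, we have $\gamma\le3D$ by Eq.~\eqref{eq:D}, and we combine
Propositions~\ref{prop:small} and~\ref{prop:reduce}. For $r_0\le r\le\sqrt2$
and $n\ge n_1$, we have $\gamma\le\beta_1$, and we combine
Propositions~\ref{prop:large} and~\ref{prop:reduce}. The finitely many
remaining dimensions are covered by Eq.~\eqref{eq:FL}, since $\gamma\le1$.
The upper bound on $c$ is Eq.~\eqref{eq:upper} for a point mass.
\end{proof}

Let $\psi$ be a nonincreasing function on $(0,\infty)$, and let
$d\nu(r)=-d\psi(r^2)$. For the kernel $\psi(|x|^2)$, the difference between the
energies of $B$ and $A$ equals $|B|^2\int\delta_r(A)\,d\nu$ whenever these
energies are finite.

\begin{prop}[General kernels]
\label{prop:kernels}
Let $\psi$ be convex and nonincreasing, with
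$\Gamma:=\int\gamma\,d\nu\in(0,\infty)$. Then
$$
\int_0^\infty\delta_r(A)\,d\nu(r)\ge c\,\Gamma\,\alpha^2(A)
$$
for all $n\ge2$ and all $A$ with $\mu(A)=1$, where $c>0$ is universal. The
inequality fails for $c>9\pi^2/4$.
\end{prop}

\begin{proof}
In the variable $t=1-r^2/2$, we have
$\Gamma=\int_{-1}^1(1-t)\beta_1(t)\varpi(t)\,dt$, where
$\varpi(t)=-2\psi'(2-2t)$ is nondecreasing. Since $\beta_1$ is even and
decreases on $[0,1]$,
$$
\int_{-1}^0(1-t)\beta_1\varpi\,dt\le\varpi(0)\int_0^1(1+t)\beta_1\,dt
\le3\int_0^1(1-t)\beta_1\varpi\,dt\,.
$$
Thus the radii $r\le\sqrt2$ contribute at least $\Gamma/4$. We integrate
Theorem~\ref{thm:ball} over these radii, and use $\delta_r\ge0$ for the others.
The last claim is Eq.~\eqref{eq:upper}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:per}]
By scaling, we may assume that $\mu(A)=1$. The statements about $\E_\lambda$
and $\Per_\lambda$, including the upper bounds on $c$, follow from
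Proposition~\ref{prop:kernels} and Eq.~\eqref{eq:Gamma}.

Finally, let $A$ have finite perimeter, with unit normal $\nu_A$. Then
$|A\setminus(z+A)|\le\frac12\int_{\partial^*\!A}|z\cdot\nu_A|$, and so
$$
\int_{|z|<r}|A\setminus(z+A)|\,dz\le\frac{|B^{n-1}|}{n+1}\,r^{n+1}\Per(A)\,.
$$
For the ball, the two sides are asymptotically equal as $r\to0$. The left hand
sides for $A$ and $B$ differ by $|B|^2\delta_r(A)$, and
$\gamma(r)\sim\frac\kappa2r^{n+1}$. Letting $r\to0$ in Theorem~\ref{thm:ball},
we obtain
$$
\Per(A)-\Per(B)\ge\frac c2\,|B|\,\alpha^2(A)=\frac c{2n}\Per(B)\,\alpha^2(A)\,.
$$
The upper bound on $c$ follows from the last line of
Example~\ref{ex:squeeze}.
\end{proof}

\end{document}
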